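# The Chang model over the derived model, without hod mice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sargsyan proved that, inside a hod mouse, one can add countable sequences of ordinals to the derived model without losing determinacy. We prove this in ZFC at every Woodin limit of Woodin cardinals, for all countable sequences of ordinals and with no iterability hypothesis. If the cardinal is also $\Sigma_2$-correct, all the club filters can be added too, and they make $\omega_1$ supercompact. This proves a conjecture of Müller and Sargsyan. It also follows that a single Woodin limit of Woodin cardinals implies $\mathsf{AD}^+$ in the Chang model.

## 1. Introduction

Let $\delta$ be an inaccessible limit of Woodin cardinals and let $g\subseteq\mathrm{Col}(\omega,{<}\delta)$ be $V$-generic. Write $\mathbb R=\omega^\omega$ and $\mathbb R^*=\mathbb R^{V[g]}$. Let $\Gamma^*$ consist of the sets $p[T]\cap\mathbb R^*$, where $T$ is a ${<}\delta$-absolutely complemented tree in some $V[g{\restriction}\xi]$ with $\xi<\delta$. The derived model is $L(\Gamma^*,\mathbb R^*)$.

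For $\alpha\ge\omega$, let $\mu_\alpha$ be the club filter on $\mathcal P_{\omega_1}(\alpha^\omega)$. Here a club is a cofinal set closed under unions of increasing $\omega$-chains. For $\Gamma\subseteq\mathcal P(\mathbb R)$ and $\Lambda\le\mathrm{Ord}$, put
$$C(\Gamma,\Lambda)=L(\mathrm{Ord}^\omega,\Gamma)[\langle\mu_\alpha:\omega\le\alpha<\Lambda\rangle].$$
Thus $C(\emptyset,0)$ is the Chang model and $C(\emptyset,\mathrm{Ord})$ is Woodin's Chang-plus model.

### Previous results

The following results assume that $V$ is a hod mouse.

* Sargsyan [Sa] found a hod premouse $\mathcal M$ of height $\delta^+$, with a largest cardinal $\nu$, such that $L(\mathcal M,\bigcup_{\alpha<\nu}\alpha^\omega,\Gamma^*,\mathbb R^*)\models\mathsf{AD}^+$.
* Gappo, Müller and Sargsyan [GMS] added supercompactness measures on $\mathcal P_{\omega_1}(\alpha)$, $\alpha<\nu$, to a variant of this model.
* Steel added such measures on $\mathcal P_{\omega_1}(\alpha^\omega)$ for $\alpha<\delta^+$, when $\delta$ is a measurable Woodin cardinal (see [GMS, §1]).

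Woodin showed that a proper class of Woodin limits of Woodin cardinals implies $\mathsf{AD}^+$ in the Chang and Chang-plus models, and supercompactness of $\omega_1$ in the latter (see [GMS, Theorem 1.3]). Gappo and Sargsyan [GS] obtained $\mathsf{AD}^+$ in the Chang model from a hod pair with a Woodin limit of Woodin cardinals and a universally Baire strategy.

Two conjectures ask for versions of Sargsyan's theorem without hod mice.

* [GMS, Conjecture 1.4] says that if $\delta$ is a Woodin limit of Woodin cardinals, then $C(\Gamma^*,0)$ and $C(\Gamma^*,\mathrm{Ord})$ satisfy $\mathsf{AD}_{\mathbb R}$ + "$\Theta$ is regular", and $\omega_1$ is supercompact in the latter.
* Müller and Sargsyan [MS, §1] conjecture the $\mathsf{AD}^+$ assertion of Corollary B below.

### New results

**Theorem A (ZFC).** *Let $\delta$ be a Woodin limit of Woodin cardinals and let $g\subseteq\mathrm{Col}(\omega,{<}\delta)$ be $V$-generic. The following hold in $V[g]$.*

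1. *The sets of reals of $L(\mathrm{Ord}^\omega,\Gamma^*,\mathbb R^*)$ are exactly the members of $\Gamma^*$. This model satisfies $\mathsf{DC}+\mathsf{AD}^++\mathsf{AD}_{\mathbb R}$.*
2. *If $V_\delta\prec_{\Sigma_2}V$, the same is true of $C(\Gamma^*,\mathrm{Ord})$. In that model every $\mu_\alpha$ is an ultrafilter and $\omega_1$ is supercompact.*
3. *With no additional hypothesis, there is $\Lambda>\delta$ such that (1) holds for $C(\Gamma^*,\Lambda)$, every $\mu_\alpha$ with $\alpha<\Lambda$ is an ultrafilter there, and $\omega_1$ is $\mathcal P(\mathbb R)$-supercompact there. If $\delta$ is measurable in $V$, one can take $\Lambda\ge\delta^+$.*

*These models are the same whether the club filters are computed in $V[g]$ or in $V(\mathbb R^*)$.*

The hypothesis of (2) holds if $\delta$ is strong or a limit of strong cardinals.

**Corollary B.** *Suppose $\kappa$ is supercompact and there is a proper class of Woodin cardinals. Let $g\subseteq\mathrm{Col}(\omega,{<}\kappa)$ be generic, and let $\Gamma^\infty_g$ be the collection of universally Baire sets of $V[g]$. Then in $V[g]$, $C(\Gamma^\infty_g,\mathrm{Ord})$ satisfies $\mathsf{AD}^++\mathsf{AD}_{\mathbb R}$ + "$\omega_1$ is supercompact".*

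**Corollary C.** *If $\delta$ is a Woodin limit of Woodin cardinals, then every set of reals in the Chang model is ${<}\delta$-universally Baire, and the Chang model satisfies $\mathsf{AD}^+$. The Chang-plus model of $V_\delta$ satisfies $\mathsf{AD}^+$ + "$\omega_1$ is supercompact".*

**What is not proved.** Theorem A removes the hod mouse from the determinacy part of Sargsyan's theorem, at the cost of assuming that $\delta$ is Woodin. It does not produce his covering structure $\mathcal M$. Two parts of the conjecture in [GMS] remain unproved: the regularity of $\Theta$, and clause (2) without $\Sigma_2$-correctness. We claim no new consistency bound for supercompactness of $\omega_1$; see [BLS] for that.

**Method.** Let $j:V\to M$ be the stationary tower embedding at $\delta$. The main step is the equation
$$\mathcal P(\mathbb R^*)\cap M\cap V(\mathbb R^*)=\Gamma^*.$$
Its proof adapts Woodin's tree production lemma [St]. We work below a single tower condition and build the trees after its support has been collapsed. The use of $j$ to compare Chang models is due to Woodin [L1, §3.1].

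## 2. Preliminaries

From now on, $\delta$ is a Woodin limit of Woodin cardinals.

### 2.1. Quoted results

Let $\mathbb Q=\mathbb Q_{<\delta}$ be the countable stationary tower, let $H\subseteq\mathbb Q$ be $V$-generic, and let $j:V\to M$ be the generic embedding. For $f\in V$ with domain $\mathcal P_{\omega_1}(V_\beta)$, $\beta<\delta$, write $[f]=j(f)(j''V_\beta)$. We abbreviate $[u\mapsto x_u]$ to $[x_u]$. Primes denote the corresponding objects for another generic $H'$.

The following facts are due to Woodin [L1, §§2.5, 2.7, 3.1].

**(T1)** $M$ is transitive and closed under $\omega$-sequences in $V[H]$, and $j(\omega_1)=\delta=\omega_1^{V[H]}$. Every element of $M$ has the form $[f]$. For $a\in\mathbb Q$, we have $a\in H$ iff $j''\bigcup a\in j(a)$.

**(T2)** Let $I$ be the set of Woodin $\gamma<\delta$ for which $H_\gamma=H\cap\mathbb Q_{<\gamma}$ is $V$-generic. Then $I$ is unbounded in $\delta$, and every real of $V[H]$ lies in some $V[H_\gamma]$ with $\gamma\in I$. For $\gamma\in I$, the analogue of (T1) holds for $j_\gamma:V\to M_\gamma\subseteq V[H_\gamma]$. In a further extension there is a $V$-generic $g\subseteq\mathrm{Col}(\omega,{<}\delta)$ with $\mathbb R^{V[g]}=\mathbb R^{V[H]}$.

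**(T3)** For dense $D\subseteq\mathbb Q$ and $\beta<\delta$, there is a least inaccessible $\nu=\nu(D,\beta)\in(\beta,\delta)$ such that $D\cap V_\nu$ is semiproper in $\mathbb Q_{<\nu}$. This has the following consequence. Suppose $\chi$ is a large regular cardinal and $X\prec H(\chi)$ is countable, with $\delta,D,\beta\in X$. Then there are a countable $X'\prec H(\chi)$ and $d\in D\cap V_\nu\cap X'$ with
$$X\subseteq X',\qquad X'\cap V_\beta=X\cap V_\beta,\qquad X'\cap\textstyle\bigcup d\in d.$$

For a homogeneity system $\bar\nu=\langle\nu_s:s\in\omega^{<\omega}\rangle$, let $S_{\bar\nu}$ be the set of reals $x$ whose tower $\langle\nu_{x\restriction n}:n<\omega\rangle$ is countably complete. Let $\mathrm{Hom}_{<\delta}$ consist of the sets which, for every $\eta<\delta$, have this form with $\eta$-complete measures.

**(H)** (Martin, Solovay, Steel, Woodin; see [St].) At a limit $\delta$ of Woodin cardinals, $\mathrm{Hom}_{<\delta}$ is the collection of ${<}\delta$-universally Baire sets, and its members are determined. If $\bar\nu$ is $\eta$-complete, then $S_{\bar\nu}$ is ${<}\eta$-universally Baire. In extensions by forcing of size ${<}\eta$, the lifted system defines the canonical extension of $S_{\bar\nu}$.

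**(D1)** (Woodin; see [St].) $L(\Gamma^*,\mathbb R^*)\models\mathsf{AD}^+$, and the members of $\Gamma^*$ are Suslin and co-Suslin there. Since $\delta$ is a limit of ${<}\delta$-strong cardinals, the model also satisfies $\mathsf{AD}_{\mathbb R}$.

**(D2)** (Woodin; see [L2].) Suppose $N_0,N_1$ are transitive ZF models with the same reals and $\mathcal P(\mathbb R)\cap N_0\subseteq N_1$. If $N_1\models\mathsf{AD}^+$, then $N_0\models\mathsf{AD}^+$.

**(D3)** (Martin, Kunen; see [MaS], [L2].) Under $\mathsf{AD}^+$, every Suslin and co-Suslin set is $S_{\bar\nu}$ for a system of measures on $\kappa^{<\omega}$ with $\kappa<\Theta$. Each such measure is ordinal definable.

### 2.2. The symmetric model

Fix $H$, and fix $g$ as in (T2). By homogeneity of the collapse, it suffices to prove Theorem A for this $g$. Put
$$W=V(\mathbb R^*)=\bigcup_\xi L(V_\xi,\mathbb R^*).$$
Formulas may use a predicate for $V$. We use Solovay's standard facts about the collapse:

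* Every element of $W$ is definable in $W$ from a real and an element of $V$.
* Every real lies in $V[k]$ for some $V$-generic $k\subseteq\mathrm{Col}(\omega,\eta)$ with $\eta<\delta$ and $k\in W$.
* For every real $x$, $V[g]$ is a $\mathrm{Col}(\omega,{<}\delta)$-extension of $V[x]$.

Fix an absolute coding $x\mapsto r_x$ of the $\omega$-sequences of countable ordinals by reals.

**Lemma 1.** *Every $s\in\alpha^\omega$ in $V[H]$ or $V[g]$ equals $e\circ r_x$ for some $x\in\mathbb R^*$ and some $e:\eta\to\alpha$ in $V$ with $\eta<\delta$. Hence $M$, $V[H]$, $W$ and $V[g]$ have the same $\omega$-sequences of ordinals.*

*Proof.* Both forcings have size $\delta$, so the range of $s$ is covered by the range of a function in $V$ with domain $\delta$. Since $\delta$ remains regular, a proper initial segment of this function suffices. ∎

Suppose $\kappa<\delta$ and $V_\kappa\prec V_\delta$. A countable set of reals $\rho\in W$ is **$\kappa$-symmetric** if:

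1. $\mathbb R\cap V[x,y]\subseteq\rho$ whenever $x,y\in\rho$;
2. every $x\in\rho$ is generic over $V$ for a forcing in $V_\kappa$;
3. every element of $V_\kappa$ is countable in $V[x]$ for some $x\in\rho$.

**Lemma 2.** *For each formula $\Phi$ there is a formula $\Phi^*$, independent of $H$, such that for all $p\in V$, all $\kappa$-symmetric $\rho$ and all $z\in\rho$,*
$$W\models\Phi(\rho,z,p)\iff V[z]\models\Phi^*(\delta,\kappa,z,p).$$

*Proof.* We construct a $V[z]$-generic $h\subseteq\mathrm{Col}(\omega,{<}\kappa)$ in $W$ with $\rho=\bigcup_{\beta<\kappa}\mathbb R^{V[z][h\restriction\beta]}$.

Enumerate $\rho$ as $\langle x_n\rangle$, and the dense sets in $V[z]$ as $\langle D_n\rangle$. Suppose $h_n\subseteq\mathrm{Col}(\omega,{<}\beta_n)$ is $V[z]$-generic and lies in $V[y]$ for some $y\in\rho$. Choose $q\in D_n$ whose part below $\beta_n$ is in $h_n$. By (1) and (2), $x_n$ is generic over $V[z][h_n]$ for a forcing of size ${<}\kappa$. The factor lemma gives $\beta_{n+1}<\kappa$ and a generic $h_{n+1}\supseteq h_n\cup\{q\}$ with $x_n\in V[z][h_{n+1}]$. By (1) and (3), we can find $h_{n+1}$ in $V[y']$ for some $y'\in\rho$. Let $h=\bigcup_n h_n$.

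Now $V[g]$ is a collapse extension of $V[z][h]$, and $\rho$ has a symmetric name. By homogeneity of the two collapses, the truth of $\Phi(\rho,z,p)$ in $W$ is decided over $V[z]$ by the empty condition. ∎

A **presentation** of a set $S\in M\cap W$ consists of an infinite $\gamma<\delta$, a stationary $a\subseteq\mathcal P_{\omega_1}(V_\gamma)$ in $H$, functions $u\mapsto S_u$ and $u\mapsto z_u\in\mathbb R$ on $\mathcal P_{\omega_1}(V_\gamma)$, a formula $\varphi$, and $p\in V$. Writing $z=[z_u]$, we require:

**(P1)** $S=[S_u]$, and $a$ forces $[S_u]=\{x:\dot W\models\varphi(x,[z_u],p)\}$.

**(P2)** For every formula $\psi$ and every $p'\in V$, some $a'\in H$ with $a'\subseteq a$ and $\bigcup a'=V_\gamma$ decides the statement $V[[z_u]]\models\psi([z_u],p')$.

**Lemma 3.** *Every $S\in M\cap W$ has a presentation. We may take $\gamma$ arbitrarily large and $a$ below any given member of $H$.*

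*Proof.* Choose $\varphi,z,p$ defining $S$ in $W$. Write $z=\dot z^k$, where $k\subseteq\mathrm{Col}(\omega,\eta)$ is $V$-generic and $k\in W$. Since $k$ is coded by a real, $k\in M$. Take $\gamma>\eta$ large, and represent $S,z,k$ by functions $S_u,z_u,k_u$. Increasing $\gamma$ if necessary, choose $a\in H$ forcing (P1), the $V$-genericity of $[k_u]$, and $[z_u]=\dot z^{[k_u]}$.

A statement as in (P2) is decided over $V$ by some $q\in k$. In every tower ultrapower, an ordinal $\xi<\eta$ is represented by $u\mapsto\mathrm{otp}(u\cap\xi)$. So a single function $u\mapsto q_u$ represents $q$ in every tower ultrapower. Take $a'=\{u\in a:q_u\in k_u\}$. ∎

## 3. The sets of reals in $M\cap W$

**Theorem 4.** *Every set of reals in $M\cap W$ belongs to $\Gamma^*$.*

*Proof.* Let $S$ be such a set, and fix a presentation of it. For each infinite $\eta<\delta$, choose in $V$ a $\mathrm{Col}(\omega,\eta)$-name $\tau_\eta\in V_\delta$ for
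$$\{(x,y)\in\mathbb R^2:\ \Vdash_{\mathrm{Col}(\omega,<\delta)}V(\dot{\mathbb R})\models\varphi(x,y,p)\}.$$
For any tower generic $H'$ and any $V$-generic $k\subseteq\mathrm{Col}(\omega,\eta)$ in $V[H']$, homogeneity gives
$$\tau_\eta^k=\{(x,y)\in\mathbb R^2\cap V[k]:W'\models\varphi(x,y,p)\}.\tag{3.1}$$

Fix $\eta$, and fix an inaccessible $\lambda<\delta$ with $\gamma,\eta,\tau_\eta\in V_\lambda$. For countable $X\prec V_\lambda$ containing $\eta$ and $\tau_\eta$, let $N_X$ be its transitive collapse, and let $\bar\eta,\bar\tau$ be the images of $\eta,\tau_\eta$. Call $X$ **bad** if $u=X\cap V_\gamma\in a$ and there are an $N_X$-generic $k\subseteq\mathrm{Col}(\omega,\bar\eta)$ and a real $x$ with $x,z_u\in N_X[k]$ and
$$x\in S_u\iff(x,z_u)\notin\bar\tau^k.$$

*The set $b$ of bad $X$ is nonstationary in $V$.* Otherwise $b$ is a condition below $a$. Let $H'\ni b$ be generic. By (T1), the pointwise image of $V_\lambda$ under $j'$ lies in $j'(b)$, and its transitive collapse is $V_\lambda$. So $M'$ contains a $V$-generic $k$ and a real $x$ such that $x,z'\in V[k]$ and
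$$x\in S'\iff(x,z')\notin\tau_\eta^k.$$
This contradicts (P1) and (3.1).

Choose in $V$ a function $c:V_\lambda^{<\omega}\to V_\lambda$ such that no set closed under $c$ is bad.

Now work in $V[H]$. Let $X\prec V_\lambda$ be closed under $c$, with $V_\gamma\cup\{\eta,\tau_\eta\}\subseteq X$. The set $X$ need not belong to $V$. It is countable, so $j''X$ is a countable set in $M$. Moreover, $j''X\prec j(V_\lambda)$ is closed under $j(c)$, has transitive collapse $N_X$, and satisfies
$$j''X\cap j(V_\gamma)=j''V_\gamma\in j(a).$$
By elementarity, $j''X\notin j(b)$. Since $M$ has all the reals of $V[H]$, every $N_X$-generic $k\in V[H]$ and real $x$ with $x,z\in N_X[k]$ satisfy
$$x\in S\iff(x,z)\in\bar\tau^k.\tag{3.2}$$

Choose $\xi<\delta$ such that $V[g{\restriction}\xi]$ contains $z$ and an enumeration of $V_\gamma$ in type $\omega$. This choice does not depend on $\eta$. In $V[g{\restriction}\xi]$, let $T_\eta$ be the tree of attempts to build a real $x$ together with:

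* an enumeration of some $X\prec V_\lambda$ closed under $c$, with $V_\gamma\cup\{\eta,\tau_\eta\}\subseteq X$;
* a filter on $\mathrm{Col}(\omega,\eta)\cap X$ meeting all dense sets in $X$;
* names $\dot x,\dot z\in X$ for reals, which the filter evaluates as $x,z$;
* a condition in the filter forcing $(\dot x,\dot z)\in\tau_\eta$.

The fixed enumeration of $V_\gamma$ makes $V_\gamma\subseteq X$ a closed requirement. The other requirements are closed once witnesses are listed. Define $U_\eta$ in the same way, with $\notin$ in the last clause.

By (3.2), in $V[H]$ we have $p[T_\eta]\subseteq S$ and $p[U_\eta]\cap S=\emptyset$. Given $x\in\mathbb R^*$, choose $\eta$ and a $V$-generic $k\subseteq\mathrm{Col}(\omega,\eta)$ in $W$ with $x,z\in V[k]$. Taking $X=V_\lambda$ shows that $x\in p[T_\eta]\cup p[U_\eta]$.

All the choices of $\tau_\eta,\lambda,c$ can be made simultaneously in $V$. So the disjoint sums $T=\bigoplus_\eta T_\eta$ and $U=\bigoplus_\eta U_\eta$ belong to $V[g{\restriction}\xi]$. On $\mathbb R^*$ they project to $S$ and its complement. Every forcing of size ${<}\delta$ over $V[g{\restriction}\xi]$ has generics in $V[g]$ below every condition. Thus $T,U$ are ${<}\delta$-absolutely complementing in $V[g{\restriction}\xi]$, and $S\in\Gamma^*$. ∎

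The converse follows by an argument from Woodin's proof of the derived model theorem [St].

**Lemma 5.** *$\Gamma^*\subseteq j(\mathrm{Hom}_{<\delta})$, and $\Gamma^*\in M\cap W$.*

*Proof.* Let $A\in\Gamma^*$. For $\varepsilon\in I$, put $A_\varepsilon=A\cap V[H_\varepsilon]$. Choose $\gamma\in I$ such that $V[H_\gamma]$ contains absolutely complementing trees for $A$.

Fix $\gamma'\in I$ above $\gamma$ and a cardinal $\eta\in(\gamma',\delta)$. By (H) and the Lévy–Solovay theorem, $A_\gamma$ is defined in $V[H_\gamma]$ by a system generated by $\eta$-complete measures $\nu_s\in V$. The same system defines $A_{\gamma'}$ in $V[H_{\gamma'}]$.

Let $\varepsilon\in\{\gamma,\gamma'\}$, and let $\langle\nu_n\rangle\in V[H_\varepsilon]$ be a tower of these measures. We claim that it is countably complete in $V[H_\varepsilon]$ iff $\langle j_\varepsilon(\nu_n)\rangle$ is countably complete in $M_\varepsilon$.

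Suppose the tower is countably complete, and let $B_n\in j_\varepsilon(\nu_n)$. Represent $B_n$ by a function with values in $\nu_n$, and intersect its fewer than $\eta$ values. This gives $E_n\in\nu_n$ with $j_\varepsilon(E_n)\subseteq B_n$. The pointwise image of a fiber through the $E_n$ is a fiber through the $B_n$, and it belongs to $M_\varepsilon$.

Suppose the tower is not countably complete. Then there are ordinal-valued functions $F_n$ with $F_{n+1}(t)<F_n(t{\restriction}n)$ almost everywhere. Each $F_n$ agrees almost everywhere with a function in $V$. The images of these functions under $j_\varepsilon$ show that the image tower is not countably complete. This proves the claim.

Thus $\langle j_\varepsilon(\nu_s)\rangle_s$ defines $A_\varepsilon$ in $M_\varepsilon$. Since $\eta$ is arbitrarily large and $j_\gamma(\delta)=\delta$, we have $A_\gamma\in j_\gamma(\mathrm{Hom}_{<\delta})$. The factor embedding $M_\gamma\to M_{\gamma'}$ sends $A_\gamma$ to $A_{\gamma'}$. Since $\gamma'$ is arbitrary, the factor embedding $M_\gamma\to M$ sends $A_\gamma$ to $A$. So $A\in j(\mathrm{Hom}_{<\delta})$.

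The class $\Gamma^*$ is closed under complements and continuous preimages. It is therefore an initial segment of the Wadge prewellordering of $j(\mathrm{Hom}_{<\delta})$, so it belongs to $M$. It belongs to $W$ because it is the collection of Suslin and co-Suslin sets of $W$. ∎

## 4. Master conditions

Suppose $\kappa<\delta$ and $V_\kappa\prec V_\delta$. Let $\mathcal D_\kappa$ be the family of dense $D\subseteq\mathbb Q$ in $V$ such that $\nu(D,\beta)<\kappa$ for all $\beta<\kappa$. Call $H$ **$\kappa$-good** if $H\cap D\cap V_\kappa\ne\emptyset$ for every $D\in\mathcal D_\kappa$. Put
$$N_\kappa=\{[f]:f\in V_\kappa\}.$$

The next lemma combines Woodin's presaturation argument with Solovay's coding by stationary partitions.

**Lemma 6.** *Let $\gamma,\lambda<\kappa$ be infinite, and let $a\subseteq\mathcal P_{\omega_1}(V_\gamma)$ be stationary. For each $u\in a$, let $R_u\subseteq\mathcal P_{\omega_1}(V_\lambda)$ be stationary. Then some $b\le a$ forces that the generic is $\kappa$-good and that $N_\kappa\cap j(V_\lambda)\in[R_u]$.*

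*Proof.* Work in $V$. For countable $X$, put
$$\mathrm{val}(X)=\{f(X\cap V_\beta):f,\beta\in X\cap V_\kappa,\ \mathrm{dom}f=\mathcal P_{\omega_1}(V_\beta)\}.$$
Let $b$ consist of the countable $X\subseteq V_{\kappa+1}$ such that:

* $u=X\cap V_\gamma\in a$, and $\mathrm{val}(X)\cap V_\lambda\in R_u$;
* whenever $D\in\mathcal D_\kappa$ and $D\cap V_\kappa\in X$, there is $d\in D\cap V_\kappa\cap X$ with $X\cap\bigcup d\in d$.

If $b$ is stationary, applying (T1) to $j''V_{\kappa+1}$ gives both conclusions.

To prove stationarity, fix $c:V_{\kappa+1}^{<\omega}\to V_{\kappa+1}$. Take a countable $X_0\prec H(\chi)$, for large regular $\chi$, containing $c,\delta,\kappa,\gamma,\lambda$ and with $u=X_0\cap V_\gamma\in a$.

*Extension step.* Suppose $X_0\subseteq X\prec H(\chi)$ is countable, $\beta\in X\cap\kappa$, $D\in X\cap\mathcal D_\kappa$, and $y\in V_\lambda$. We find a countable $X'\prec H(\chi)$ extending $X$, with $X'\cap V_\beta=X\cap V_\beta$, such that $y\in\mathrm{val}(X')$ and some $d\in D\cap V_\kappa\cap X'$ has $X'\cap\bigcup d\in d$.

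First apply (T3) to obtain $Y\supseteq X$ and $d\in V_\nu$, where $\nu=\nu(D,\beta)<\kappa$. Let $\zeta<\kappa$ be the least measurable cardinal above $\nu$ and $\lambda$. Choose in $Y$ a normal measure $U$ on $\zeta$ and a sequence $\langle E_w:w\in V_\lambda\rangle$ of disjoint stationary subsets of $\zeta\cap\mathrm{cof}(\omega)$. Let $f\in Y\cap V_\kappa$ be the function on $\mathcal P_{\omega_1}(V_\zeta)$ given by $f(x)=w$ if $\sup(x\cap\zeta)\in E_w$, and $f(x)=\emptyset$ if there is no such $w$.

Put $A=\bigcap(U\cap Y)$. Choose a limit point $\xi\in E_y$ of $A$, and a cofinal $t\subseteq A\cap\xi$ of type $\omega$. Let
$$X'=\{h(s):h\in Y,\ \mathrm{dom}\,h=[\zeta]^{<\omega},\ s\in[t]^{<\omega}\}.$$
Then $Y\cup t\subseteq X'\prec H(\chi)$. Rowbottom's theorem, applied in $Y$, gives $X'\cap V_\nu=Y\cap V_\nu$. Every member of $A$ is closed under every $h:[\zeta]^{<\omega}\to\zeta$ in $Y$, so $\sup(X'\cap\zeta)=\xi$. Hence $f(X'\cap V_\zeta)=y$.

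This completes the extension step. Its two conclusions persist to any extension of $X'$ with the same intersection with $V_\zeta$.

Now take a countable $N\prec H(\chi')$, for much larger $\chi'$, with $H(\chi),X_0\in N$ and $N\cap V_\lambda\in R_u$. Repeat the extension step $\omega$ times, choosing each extension in $N$. We obtain increasing $X_n\in N$ and $\beta_n\in X_n\cap\kappa$, with $\beta_0=\gamma$ and $X_{n+1}\cap V_{\beta_n}=X_n\cap V_{\beta_n}$. Take $\beta_{n+1}$ above the measurable cardinal used at step $n$.

Put $X=\bigcup_nX_n\subseteq N$. By bookkeeping, we treat every $D\in X\cap\mathcal D_\kappa$ and every $y\in N\cap V_\lambda$, and we make the $\beta_n$ cofinal in $X\cap\kappa$.

Then $N\cap V_\lambda\subseteq\mathrm{val}(X)$. Conversely, every member of $\mathrm{val}(X)$ equals $f(X_n\cap V_\beta)$ for some $n$ and some $f,\beta\in X_n$, so it belongs to $N$. Thus $\mathrm{val}(X)\cap V_\lambda=N\cap V_\lambda\in R_u$.

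If $D\in\mathcal D_\kappa$ and $D\cap V_\kappa\in X$, elementarity gives a member of $X\cap\mathcal D_\kappa$ with the same intersection with $V_\kappa$. So $X\cap V_{\kappa+1}$ belongs to $b$, and it is closed under $c$. ∎

For $Z\subseteq V$ and a set of reals $\rho$, define
$$\sigma_\alpha(Z,\rho)=\{e\circ r_x:x\in\rho,\ e\in Z\cap\alpha^{<\delta},\ \mathrm{ran}\,r_x\subseteq\mathrm{dom}\,e\}.$$
This definition does not mention $H$. Below, $\theta$ is a regular cardinal sufficiently large relative to $\alpha$ and $\delta$. If $\delta\in Z\prec H(\theta)^V$ and $Z\cap\delta=\kappa\in\delta$, then $Z\cap V_\delta=V_\kappa\prec V_\delta$.

**Lemma 7.** *Suppose $Z\in V[H]$ is countable, $\delta,\alpha\in Z\prec H(\theta)^V$, and $Z\cap\delta=\kappa\in\delta$. Suppose $H$ is $\kappa$-good. Then $\rho=N_\kappa\cap\mathbb R^*$ is $\kappa$-symmetric, and*
$$Z[H]\cap\alpha^\omega=\sigma_\alpha(Z,\rho).$$
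*If $\alpha^\omega\subseteq j(V_\lambda)$ for some $\lambda<\delta$, this set also equals $N_\kappa\cap\alpha^\omega$.*

*Proof.* Every dense $D\in Z$ belongs to $\mathcal D_\kappa$, so $H$ meets $D\cap Z$. Hence $Z[H]\prec H(\theta)^V[H]$ and $Z[H]\cap V=Z$. The usual proofs of these two facts do not require $Z\in V$.

The map $f\mapsto[f]$, for $f\in V_\delta$, is definable in $H(\theta)^V[H]$ from $V_\delta$ and $H$. By elementarity, its range meets $Z[H]$ in exactly $N_\kappa$. This gives $Z[H]\cap\mathbb R^*=\rho$, and also $Z[H]\cap\alpha^\omega=N_\kappa\cap\alpha^\omega$ when $\alpha^\omega\subseteq j(V_\lambda)$.

The three clauses of $\kappa$-symmetry follow by elementarity, since each $\mathbb R\cap V[x,y]$ is countable. Finally, Lemma 1 and elementarity show that the members of $Z[H]\cap\alpha^\omega$ are exactly the sequences $e\circ r_x$ with $e\in Z$ and $x\in\rho$. ∎

## 5. The club filters

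Fix $\alpha\ge\omega$ and $S\subseteq\mathcal P_{\omega_1}(\alpha^\omega)$ with $S\in M\cap W$.

**Lemma 8.** *If $\alpha<j(\delta)$, then in $M$ either $S$ or its complement contains a club.*

*Proof.* Suppose not. Take a presentation of $S$ and a function $u\mapsto\alpha_u<\delta$ such that $a$ forces $[\alpha_u]=\alpha$. We may assume that $S_u$ is stationary and co-stationary in $\mathcal P_{\omega_1}(\alpha_u^\omega)$ for each $u\in a$. Choose $\lambda<\delta$ with $\alpha_u^\omega\subseteq V_\lambda$ for all $u$. Then
$$R^1_u=\{X\in\mathcal P_{\omega_1}(V_\lambda):X\cap\alpha_u^\omega\in S_u\}$$
and its complement $R^0_u$ are both stationary.

In $V$, choose $Z\prec H(\theta)$ of size ${<}\delta$, containing $\delta,\alpha,\gamma,\lambda$, with $Z\cap\delta=\kappa\in\delta$. By Lemma 2, for $\kappa$-symmetric $\rho$ containing $z$, the statement
$$W\models\varphi(\sigma_\alpha(Z,\rho),z,p)\tag{5.1}$$
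is equivalent to a statement about $V[z]$ with parameters $z$ and elements of $V$. By (P2), some stationary $a'\subseteq a$ decides that statement.

For $i=0,1$, apply Lemma 6 to $a'$ and $\langle R^i_u\rangle$, and take a generic containing the resulting condition. In that extension, let $\rho$ be the set of reals in $N_\kappa$. It contains $[z_u]$. By Lemma 7, it is $\kappa$-symmetric and $\sigma_\alpha(Z,\rho)=N_\kappa\cap\alpha^\omega$. This set belongs to $[S_u]$ exactly when $i=1$. By (P1), statement (5.1) therefore holds for $i=1$ and fails for $i=0$. This contradicts the choice of $a'$. ∎

The next lemma has no restriction on $\alpha$.

**Lemma 9.** *If $S$ contains a club in $M$, then $S$ contains a club belonging to $W$.*

*Proof.* A club of $M$ is a club in $V[H]$. Take a presentation of $S$ and a name $\dot E$ such that $a$ forces that $\dot E$ is a club in $\mathcal P_{\omega_1}(\alpha^\omega)$ contained in $[S_u]$. Put $P=\{\delta,\alpha,\gamma,\dot E\}$, and take $\theta$ large with $P\in H(\theta)^V$.

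In $W$, call $Z$ a **$\kappa$-hull** if it is countable, $P\subseteq Z\prec H(\theta)^V$, and $Z\cap\delta=\kappa$.

*Claim.* If $Z$ is a $\kappa$-hull and $\rho$ is $\kappa$-symmetric with $z\in\rho$, then $\sigma_\alpha(Z,\rho)\in S$.

Suppose the claim fails for some $\kappa$ and $\rho$. Then $W$ satisfies
$$\text{there is a $\kappa$-hull $Z$ with }\neg\varphi(\sigma_\alpha(Z,\rho),z,p).\tag{5.2}$$
Apart from $\rho$ and $z$, all parameters in (5.2) belong to $V$. By Lemma 2 and (P2), some stationary $a'\subseteq a$ forces that (5.2) holds for every $\kappa$-symmetric set containing $[z_u]$.

Lemma 6 gives a $\kappa$-good $H'\ni a'$. By homogeneity, $W'$ contains a $\kappa$-hull. So by Lemma 7, the set $\rho'$ of reals in $N'_\kappa$ is $\kappa$-symmetric. It contains $z'$. Let $Z'$ witness (5.2) for $\rho'$. By Lemma 7,
$$\sigma_\alpha(Z',\rho')=Z'[H']\cap\alpha^\omega\in\dot E^{H'}\subseteq S',$$
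because $Z'[H']$ is a countable elementary submodel containing the club. This contradicts (P1) and proves the claim.

We now define the club. Fix in $V$ a wellordering of $H(\theta)^V$. For $s\in\alpha^\omega$, let $e_s$ be the least $e$ as in Lemma 1. For countable $\sigma\subseteq\alpha^\omega$, put $\rho_\sigma=\sigma\cap\mathbb R^*$. Let $Z_\sigma$ be the Skolem hull in $H(\theta)^V$ of
$$P\cup\{e_s:s\in\sigma\}\cup\bigcup_{x\in\rho_\sigma}\mathrm{ran}\,r_x.$$
Let $K$ be the set of $\sigma$ such that $z\in\rho_\sigma$, $\sigma=\sigma_\alpha(Z_\sigma,\rho_\sigma)$, and for some $\kappa$, $Z_\sigma$ is a $\kappa$-hull and $\rho_\sigma$ is $\kappa$-symmetric.

Then $K\in W$, and $K\subseteq S$ by the claim. The operations defining $K$ commute with increasing $\omega$-unions, and such unions preserve the listed properties. So $K$ is closed.

To see that $K$ is cofinal, let $Y$ be a countable elementary submodel of a large $H(\chi)^{V[g]}$ containing the parameters in the definition of $K$. Put $\sigma=Y\cap\alpha^\omega$ and $\kappa=Y\cap\delta$. Then $\rho_\sigma=Y\cap\mathbb R^*$ and $\kappa\subseteq Z_\sigma\subseteq Y$. Elementarity gives $\sigma\in K$. ∎

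## 6. Proofs of the main results

We construct $C(\Gamma,\Lambda)$ by the hierarchy
$$C_0=\mathrm{tc}(\{\mathbb R,\Gamma\}),\qquad C_{\beta+1}=\mathrm{tc}\big(\mathrm{Def}(C_\beta,\in,\vec\mu\cap C_\beta)\cup\beta^\omega\big),$$
taking unions at limits. Here $\vec\mu=\{(\alpha,S):\omega\le\alpha<\Lambda,\ S\in\mu_\alpha\}$. As usual, each level is the image of some $\alpha^\omega\times(\Gamma\cup\{\emptyset\})^{<\omega}$ under a map in the model.

Call $(\Gamma,\Lambda)$ **decided** if, for $\omega\le\alpha<\Lambda$, every $S\subseteq\mathcal P_{\omega_1}(\alpha^\omega)$ in $C(\Gamma,\Lambda)$ contains or is disjoint from a club. In ZFC, this makes each such $\mu_\alpha$ a countably complete normal fine ultrafilter in $C(\Gamma,\Lambda)$. Pushing forward, $\omega_1$ is then $X$-supercompact in that model whenever $X$ is an image there of such an $\alpha^\omega$.

**Proposition 10.** *Let $\Gamma\subseteq\mathcal P(\mathbb R^*)$ belong to $M\cap W$. Assume one of the following:*

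* *(a) $\Lambda\le j(\delta)$;*
* *(b) $\delta$ is measurable in $V$ and $\Lambda=j(\delta^+)$;*
* *(c) $V_\delta\prec_{\Sigma_2}V$ and $\Lambda=\mathrm{Ord}$.*

*Then $(\Gamma,\Lambda)$ is decided in $M$, $W$ and $V[g]$. These three models compute the same $C(\Gamma,\Lambda)$, and its sets of reals belong to $\Gamma^*$.*

*Proof.* First let $\Lambda$ be arbitrary. Suppose $C_\beta$ is the same in the three models, and each relevant $S\in C_\beta$ contains or is disjoint from a club in $M$. Each such $S$ belongs to $M\cap W$. By Lemma 9, applied to $S$ or its complement, the same alternative holds in $W$ and in $V[g]$. So the three models agree on $\vec\mu\cap C_\beta$, and by Lemma 1 they agree on $C_{\beta+1}$.

Thus the hierarchies agree up to and including the first level, if there is one, that contains a set undecided in $M$. Such a set belongs to $M\cap W$, so in case (a) it contradicts Lemma 8. Hence $(\Gamma,\Lambda)$ is decided in $M$ for every $\Lambda\le j(\delta)$.

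For the other cases we argue in $V$, and then transfer the argument to $M$ by $j$. Suppose $\Delta\subseteq\mathcal P(\mathbb R)$ and $(\Delta,\Lambda)$ is decided for every $\Lambda<\delta$.

In case (b), let $i:V\to N$ be the ultrapower by a normal measure on $\delta$. Since $i(\Delta)=\Delta$ and $\delta^+<i(\delta)$, the pair $(\Delta,\delta^+)$ is decided in $N$. The model $N$ is closed under $\delta$-sequences, and $|\mathcal P_{\omega_1}(\alpha^\omega)|\le\delta$ for $\alpha<\delta^+$. So $N$ computes these club filters and $C(\Delta,\delta^+)$ correctly. Hence $(\Delta,\delta^+)$ is decided in $V$.

In case (c), the statement "$(\Delta,\Lambda)$ is not decided for some ordinal $\Lambda$" is $\Sigma_2$ in $\Delta$, because any witness can be verified in a large enough $V_\xi$. It fails in $V_\delta$, so it fails in $V$. Each level of $C(\Delta,\mathrm{Ord})$ is a level of $C(\Delta,\Lambda)$ for large $\Lambda$. Hence $(\Delta,\mathrm{Ord})$ is decided.

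In all three cases, therefore, $(\Gamma,\Lambda)$ is decided in $M$, and the hierarchies agree at every level. In particular $C(\Gamma,\Lambda)\subseteq M\cap W$, and Theorem 4 applies. ∎

**Proof of Theorem A.** By Lemma 5, Proposition 10 applies to $\Gamma=\Gamma^*$. Take $\Lambda=0$ for (1) and $\Lambda=\mathrm{Ord}$ for (2). For (3), take $\Lambda=j(\delta)>\delta$, or $\Lambda=j(\delta^+)\ge\delta^+$ if $\delta$ is measurable. In each case $C=C(\Gamma^*,\Lambda)$ satisfies
$$\mathcal P(\mathbb R^*)\cap C=\Gamma^*=\mathcal P(\mathbb R^*)\cap L(\Gamma^*,\mathbb R^*).$$
By (D1) and (D2), $C\models\mathsf{AD}^+$. Also $C\models\mathsf{AD}_{\mathbb R}$, since the winning strategies in $L(\Gamma^*,\mathbb R^*)$ remain winning.

By (D3), each member of $\Gamma^*$ is determined by an $\omega$-sequence from a set of measures that is wellorderable in $L(\Gamma^*,\mathbb R^*)$. So $C$ contains a surjection from some $\xi^\omega$ onto $\Gamma^*$. Since $j(\delta)$ is inaccessible in $M$, we can take $\xi<j(\delta)$.

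It follows that every nonempty set in $C$ is an image, in $C$, of some $\alpha^\omega$. Consequently $C$ is closed under $\omega$-sequences in $V[g]$, and so it satisfies $\mathsf{DC}$. Pushing forward the ultrafilters $\mu_\alpha$ gives the supercompactness assertions in (2) and (3). ∎

**Proof of Corollary B.** A supercompact cardinal $\kappa$ is a Woodin limit of Woodin cardinals, and $V_\kappa\prec_{\Sigma_2}V$. By Theorem A(2), it suffices to check that $\Gamma^\infty_g=\Gamma^*$.

In each $V[g{\restriction}\xi]$, the cardinal $\kappa$ is still $\Sigma_2$-correct, so every ${<}\kappa$-universally Baire set is universally Baire. Hence $\Gamma^*\subseteq\Gamma^\infty_g$.

Conversely, let $A\in\Gamma^\infty_g$. By (H), applied above $\kappa$, the set $A$ has a $\kappa^+$-complete homogeneity system. Its measures are generated by measures in $V$, and the countable sequence of these measures lies in some $V[g{\restriction}\xi]$. There it defines a ${<}\kappa$-universally Baire set whose canonical extension is $A$. So $A\in\Gamma^*$. ∎

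If one uses the club filters on $\mathcal P_{\omega_1}(\alpha)$ instead, the resulting model lies between $L(\Gamma^*,\mathbb R^*)$ and $C(\Gamma^*,\mathrm{Ord})$. It therefore also satisfies $\mathsf{AD}^+$.

**Proof of Corollary C.** Apply Proposition 10(a) with $\Gamma=\emptyset$ and $\Lambda=j(\delta)$. If $A$ is a set of reals in $C(\emptyset,\delta)^V$, then
$$j(A)\in\Gamma^*\subseteq j(\mathrm{Hom}_{<\delta}).$$
So $A$ is ${<}\delta$-universally Baire.

Both the Chang model of $V$ and the Chang-plus model of $V_\delta$ are contained in $C(\emptyset,\delta)^V$. Their images under $j$ satisfy $\mathsf{AD}^+$ by (D1) and (D2), so they do too. By elementarity, $(\emptyset,\delta)$ is decided in $V$. Hence $\omega_1$ is supercompact in the Chang-plus model of $V_\delta$. ∎
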